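\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\sm}{\setminus}
\newcommand{\W}{{\bf W}}
\newcommand{\bu}{{\bf u}}
\newcommand{\ms}{\medskip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Deg}{Deg}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{Optimal regularity of the free boundaries\\ for a localization functional with many phases}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.}
We consider the minimizers of the many-phase functional of David, Filoche, Jerison, and Mayboroda. We prove that the boundary of a nondegenerate phase is of class $C^{1,1/2}$ outside of a singular set as small as in the one-phase problem, including where it meets other phases or the fixed boundary. No nondegeneracy is required from the other phases, so triple points may occur. We also find the best exponent for every H\"older class of volume weights.

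\ms\noindent{\bf R\'esum\'e.}
On d\'etermine la r\'egularit\'e optimale, $C^{1,1/2}$, du bord d'une phase non d\'eg\'en\'er\'ee pour la fonctionnelle de David, Filoche, Jerison et Mayboroda, sans hypoth\`ese de non-d\'eg\'en\'erescence sur les autres phases.

\ms\noindent{\bf Key words.} Free boundary problem; many phases; branch points; Signorini problem.

\ms\noindent AMS classification: 35R35, 49Q20, 35B65.

\tableofcontents

\section{Introduction}

In \cite{DFJM}, David, Filoche, Jerison, and Mayboroda introduced a functional whose minimizers split a domain into regions where the eigenfunctions of a Schr\"odinger operator are expected to live. Our purpose is to find the exact regularity of the boundaries of these regions.

Let us recall the problem. We are given an open set $\Omega\subset\R^n$, $n\ge2$, and an integer $N\ge1$. A pair $(\bu,\W)$ is admissible when $W_1,\dots,W_N$ are disjoint Borel subsets of $\Omega$, and each $u_i\in W^{1,2}(\R^n)$ vanishes almost everywhere outside of $W_i$. Some of the $u_i$ may be required to be nonnegative. The functional is
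\begin{equation}\label{J}
J(\bu,\W)=\sum_{i=1}^N\int\big(|\nabla u_i|^2+f_iu_i^2-g_iu_i\big)+F(\W).
\end{equation}
We fix a minimizer $(\bu,\W)$ and a number $\theta\in(0,1]$. As in the global Lipschitz theorem of \cite{DFJM}, we assume that
\begin{equation}\label{H1}
\begin{gathered}
\Omega\text{ is bounded and of class }C^{1,\theta},\qquad f_i,g_i\in L^\infty,\qquad f_i\ge0,\\
|F(\W')-F(\W'')|\le C\sum_i|W_i'\,\Delta\,W_i''|\ \text{ for all }\W',\W''.
\end{gathered}
\end{equation}
We also assume that there are functions $\lambda_i\in C^{0,\theta}(\R^n)$ such that, if $r\le1$ and $\W'$ coincides with $\W$ outside of $B(x,r)$,
\begin{equation}\label{H2}
\Big|F(\W')-F(\W)-\sum_i\lambda_i(x)\big(|W_i'|-|W_i|\big)\Big|\le Cr^{n+\theta}.
\end{equation}
This is condition (18.11) of \cite{DFJM}, with a rate. (We use the numbering of the arXiv version.) It holds when $F(\W)=\sum_i\int_{W_i}q_i$ with $q_i\in C^{0,\theta}$, and when $F$ is a $C^{1,\theta/n}$ function of the volumes $|W_i|$.

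The \emph{phases} of $\bu$ are the functions $(u_i)_+$, and the $(u_i)_-$ when $u_i$ may change signs. We list them as $v_1,\dots,v_m$. They are Lipschitz, and we set $\Omega_j=\{v_j>0\}$ and $\Gamma_j=\p\Omega_j$. If $v_j$ comes from $u_i$, its \emph{weight} is
\[
Q_j=\lambda_i-\min(0,\lambda_1,\dots,\lambda_N)\ge0 .
\]
Denote by $n^*$ the smallest dimension in which the one-phase functional $\int|\nabla V|^2+{\bf 1}_{\{V>0\}}$ has a nonflat homogeneous minimizer. It is known that $5\le n^*\le7$ \cite{JS,DJ}, and the recent preprint \cite{O} gives $n^*=7$. Our proofs do not depend on this value.

\begin{thm}\label{main}
Assume \eqref{H1} and \eqref{H2}. Set $\gamma=\min(\theta,1/2)$ if $\theta\ne1/2$, and take any $\gamma\in(0,1/2)$ if $\theta=1/2$. Then each $\Gamma_j$ is the disjoint union of three sets $\Reg_j$, $\Sing_j$, and $\Deg_j$ with the following properties.

\noindent{\rm(i)} $\Reg_j$ is open in $\Gamma_j$. Near each of its points, $\Omega_j$ is the region above a $C^{1,\gamma}$ graph, $v_j\in C^{1,\gamma}(\overline\Omega_j)$, and $\nabla v_j\ne0$.

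\noindent{\rm(ii)} $\Sing_j$ is a relatively closed subset of $\{Q_j>0\}$. It is empty if $n<n^*$, discrete if $n=n^*$, and of Hausdorff dimension at most $n-n^*$ if $n>n^*$. It meets neither $\p\Omega$ nor the sets $\Gamma_l\cap\{Q_l>0\}$, $l\ne j$.

\noindent{\rm(iii)} If $x\in\Deg_j$, then $Q_j(x)=0$ and $v_j(y)=o(|y-x|)$ near $x$.
\end{thm}

In \cite{DFJM}, $W_i$ is called a good region when there is a $\lambda>0$ such that any small set $A\subset W_i$ can be removed from $W_i$, and possibly shared among the other regions, so that $F$ drops by at least $\lambda|A|$. Testing this with small balls and using \eqref{H2}, we see that $Q_j\ge\lambda$ on $\overline\Omega_j$ for the phases of $u_i$. So we get the following.

\begin{cor}\label{cor}
Suppose that $\theta>1/2$, and let $v_j$ be a phase of a good region. Then $\Gamma_j$ is a $C^{1,1/2}$ hypersurface outside of a closed set of dimension at most $n-n^*$, and $\Omega_j$ is an open set of class $C^{1,1/2}$ if $n<n^*$. The other regions need not be good.
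\end{cor}

The next result says that the exponent is the best one for every $\theta$, that the exception at $\theta=1/2$ is real, and that nothing more can be said about $\Deg_j$.

\begin{thm}\label{sharp}
Let $\Omega$ be the unit disk, $f_i=0$, and $F(\W)=\sum_i\int_{W_i}q_i$. In each of the following cases, we can find $N$, the $q_i$, bounded functions $g_i$, and a minimizer as described. In the first four, $0\in\Gamma_1$ and $Q_1(0)=1$.

\noindent{\rm(a)} $\theta<1/2$ is given, $q_i\in C^{0,\theta}$, and $\Gamma_1$ is not $C^{1,\gamma}$ at $0$ for any $\gamma>\theta$.

\noindent{\rm(b)} The $q_i$ are Lipschitz, $q_i=1$ and $g_i=0$ near $0$, and $\Gamma_1$ is not $C^{1,\gamma}$ at $0$ for any $\gamma>1/2$.

\noindent{\rm(c)} $q_i\in C^{0,1/2}$, and $\Gamma_1$ is not $C^{1,1/2}$ at $0$.

\noindent{\rm(d)} The $q_i$ are Lipschitz, $g_i=0$ near $0$, and $0\in\Gamma_1\cap\Gamma_2\cap\Gamma_3$.

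\noindent{\rm(e)} $q_i=0$, $\Omega_1$ is any given open set with closure in $\Omega$, and $\Deg_1=\Gamma_1$.
\end{thm}

The proof of Theorem \ref{main} is local, and applies just as well to local minimizers. In that class the bound $n-n^*$ is attained by one-phase cones.

\ms
Let us compare this with earlier work. In \cite{DFJM}, the boundary of a good phase is shown to be locally uniformly rectifiable, and its blow-up limits are studied. When \emph{all} the phases are good, there are no triple points (\cite[Lemma 21.1]{DFJM}; see also \cite{BV}), and the problem reduces to the one- and two-phase problems of \cite{AC,ACF}. For two phases with positive weights, $C^{1,\eta}$ regularity at the branch points, for some $\eta>0$, was proved in the plane in \cite{SV,STV}, and in all dimensions by De Philippis, Spolaor, and Velichkov \cite{DSV}. They also treat a spectral problem with many phases and positive weights, and \cite{SiV} extends their theorem to vector-valued phases. The exponent $1/2$ was obtained by Chang-Lara and Savin \cite{ChS} for one phase against a fixed wall, and by Ferreri and Velichkov \cite{FV} for two phases that lie on the same side. In the plane, with constant weights and no right-hand side, the branch points are described much more precisely in \cite{DSV2,FSV}.

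Theorem \ref{main} goes further in two ways. First, it does not require the other weights to be positive; by Theorem \ref{sharp}(d), no reduction to two phases is then possible. This is the situation of \cite[Section 2]{DFJM} when $F=\sum_if(|W_i|)$ with $f$ convex and decreasing, because the regions of smallest volume have weight zero. Second, it gives the optimal exponent. As far as we know, this is new for $n\ge3$ even for the classical two-phase functional with constant positive weights. We do not address the rectifiability of $\Sing_j$, nor the size of the set of branch points, which is not controlled even for smooth weights \cite{FSV}.

\ms
Here is the plan of the paper. In Section \ref{s2} we define the pressure $P_j\ge0$ that the other phases and the wall exert on $v_j$. It satisfies $|\nabla v_j|^2=Q_j+P_j$ on $\Gamma_j$, and the whole point will be to prove that $P_j$ is H\"older continuous.

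In Section \ref{s3} we approximate two flat phases by a solution of a thin two-membrane problem. This linear problem comes from \cite{DSV,ChS}, and the general scheme of improvement of flatness from De Silva \cite{D}. We use no Harnack inequality at the free boundary, and instead compare directly in hodograph variables. This gives a power rate, and constants that do not depend on the ratio of the two slopes.

In Section \ref{s4} we estimate the pressure between two flat phases. The rate lets us reach the exponent $1/2$ with a discrete form of the monotonicity of Almgren's frequency, which replaces the continuous one of \cite{ChS,FV}.

In Section \ref{s5} we deal with small phases. At each scale at most one of them matters, and it either decays or becomes flat relative to its own size. A dichotomy of this type was used by De Silva, Ferrari, and Salsa \cite{DFS} for two phases with no gap between them. Theorem \ref{main} is proved in Section \ref{s6}, and Theorem \ref{sharp} in Section \ref{s7}.

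\ms\noindent{\bf Frequently used notation.}
\par\noindent $x=(x',x_n)$, $B_R=B(0,R)$, $B_R^+=B_R\cap\{x_n>0\}$, and $B_R'=B_R\cap\{x_n=0\}$.
\par\noindent $t_\pm=\max(\pm t,0)$, and $\delta_j(x,r)=r^{-1}\sup_{B(x,r)}v_j$.
\par\noindent A function $U$ is \emph{$\e$-flat in $B(x,r)$} in the direction $\nu$, $|\nu|=1$, when
\[
((y-x)\cdot\nu-\e r)_+\le U(y)\le((y-x)\cdot\nu+\e r)_+\quad\text{for }y\in B(x,r).
\]
If $U\ge0$ and $x\in\p\{U>0\}$, inequalities on $|\nabla U(x)|$ are meant in the viscosity sense. That is, $|\nabla U(x)|\le a$ means that $|\nabla\varphi(x)|\le a$ for every $C^1$ function $\varphi$ such that $\varphi(x)=0$, $\nabla\varphi(x)\ne0$, and $\varphi_+\le U$ near $x$. We define $|\nabla U(x)|\ge a$ similarly, with $\varphi_+\ge U$.
\par\noindent The constants $C$ and $c$ may depend on the data and the minimizer, and radii are at most $1$.

\section{Blow-up limits and the pressure}\label{s2}

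In this section we gather the facts that we borrow from \cite{DFJM}, and define the pressure. Our assumptions remain true when $\theta$ is made smaller. So we may assume from now on that $\theta<1$, $\theta\ne1/2$, and $\gamma=\min(\theta,1/2)$.

By Theorem 11.1, (9.6), and the lines below (9.10) in \cite{DFJM},
\begin{equation}\label{pde}
v_j\text{ is Lipschitz},\qquad|\Delta v_j|\le C\text{ in }\Omega_j,\qquad\Delta v_j\ge-C\text{ in }\R^n.
\end{equation}
We shall treat the wall as one more phase. Take a ball $B_R$ much larger than $\Omega$, and let $v_0$ solve $-\Delta v_0=1$ in $\Omega_0=B_R\sm\overline\Omega$, with $v_0=0$ elsewhere. Then \eqref{pde} holds for $j=0$. Set $\Gamma_0=\p\Omega$. By the Schauder estimates and Hopf's lemma, $|\nabla v_0|^2$ is positive and $C^{0,\theta}$ on $\Gamma_0$; we extend it to a $C^{0,\theta}$ function $Q_0\ge c$. Set $c_0=0$, and $c_j=1$ for $j\ge1$.

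Let $J_x(w,B)=\sum_{j\ge1}\int_B\big(|\nabla w_j|^2+Q_j(x){\bf 1}_{\{w_j>0\}}\big)$. Suppose that $w_1,\dots,w_m\in W^{1,2}$ are nonnegative, have disjoint positivity sets in $\Omega$, coincide with the $v_j$ outside of $B=B(x,r)$, and that $|w-v|\le Cr$. Then
\begin{equation}\label{almost}
J_x(v,B)\le J_x(w,B)+Cr^{n+\theta}.
\end{equation}
To see this, give to each region the positivity sets of its phases in $B$. Give the rest of $B\cap\Omega$ to a region for which $\lambda_i(x)$ is smallest if this value is negative, and to no region otherwise. The terms with $f_i$ and $g_i$ change by $O(r^{n+1})$, and \eqref{H2} controls $F$.

\begin{lem}\label{nondeg}
There is $c>0$ such that $\delta_j(x,r)^2\ge cQ_j(x)$ when $j\ge1$, $x\in\overline\Omega_j$, and $r^\theta\le cQ_j(x)$.
\end{lem}

\begin{proof}
This is the usual argument of \cite{AC}. Set $q=Q_j(x)$, and suppose that $\delta_j(x,r)^2$ and $r^\theta$ are at most $\eta q$, with $\eta$ small. Test \eqref{almost} with $\chi v_j$ in place of $v_j$, where $\chi=0$ on $B(x,r/2)$ and $\chi=1$ outside of $B(x,3r/4)$. With Caccioppoli's inequality we get that $q|\Omega_j\cap B(x,r/2)|\le C\eta qr^n$. Then the mean value inequality gives $\delta_j(x,r/4)\le C\eta\,\delta_j(x,r)+Cr$. Since $r\le(\eta q)^{1/2}r^{1/2}$ and $r$ is small with $\eta$, we get that $\delta_j(x,r/4)^2\le\eta q$. We iterate and find that $v_j(x)=0$. This proves the lemma for $x\in\Omega_j$, and the general case follows by continuity.
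\end{proof}

Let $\mathcal Z$ be the set of points of $\overline\Omega$ where all the $v_j$ vanish; it contains all the $\Gamma_j$. For $x\in\mathcal Z$ and $0\le j\le m$, set
\[
I_j(t)=\int_{B(x,t)}|\nabla v_j(y)|^2|y-x|^{2-n}dy,
\]
and let $s_j(t)$ be the proportion of $\p B(x,t)$ that lies in $\Omega_j$. Let $\psi$ be the convex decreasing function given by $\psi(s)=\frac32+\frac12\log\frac1{4s}$ for $s\le\frac14$, and $\psi(s)=2(1-s)$ for $s\ge\frac14$. By \cite{FH}, the first Dirichlet eigenvalue of an open subset of the unit sphere, of proportion $s$, is at least $\psi(s)(\psi(s)+n-2)$. So the computation of \cite[Lemma 5.1]{ACF} gives
\[
tI_j'(t)\ge2h\,\big(I_j(t)-Ct^3\big)\quad\text{for }0\le h\le\psi(s_j(t))\text{ and almost every }t.
\]
The error comes from \eqref{pde}; it is $C\int_{B(x,t)}v_j|y-x|^{2-n}\le Ct^3$. Since $I_j\le Ct^2$, we get for $a\le3$ that
\begin{equation}\label{acf}
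t(I_iI_j)'\ge2a\,I_iI_j-Ct^5\quad\text{when }\psi(s_i(t))+\psi(s_j(t))\ge a.
\end{equation}
For $i\ne j$ we can always take $a=2$. Hence $t^{-4}I_iI_j+Ct$ is nondecreasing. Its limit $L_{ij}(x)$ at $t=0$ is an infimum of continuous functions of $x$, so it is upper semicontinuous on $\mathcal Z$.

Let $x\in\mathcal Z$. By \cite[Corollary 18.3]{DFJM}, every sequence $r_k\to0$ has a subsequence along which the $r_k^{-1}v_j(x+r_k\,\cdot)$ converge, locally uniformly and in $W^{1,2}_{loc}$, to functions $V_j$. Moreover $(V_1,\dots,V_m)$ is a local minimizer of $J_x$ in $\R^n$ if $x\in\Omega$, and in the tangent half space if $x\in\p\Omega$. Of course $V_0=0$ in the first case, and $V_0=Q_0(x)^{1/2}(y\cdot\nu)_+$ in the second one. There are two possibilities.

\ms\noindent{\bf Case 1.} $L_{ij}(x)>0$ for some pair $i\ne j$. Then every blow-up limit has the form $V_i=\alpha_i(y\cdot\nu)_+$, $V_j=\alpha_j(y\cdot\nu)_-$, with all the other $V_l$ equal to $0$, and
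\begin{equation}\label{slopes}
\alpha_k^2=Q_k(x)+c_kP(x)>0\ \text{ for }k=i,j,\quad\text{with }P(x)\ge0.
\end{equation}
For $i,j\ge1$ this is \cite[Corollary 19.4]{DFJM}. For $i=0$ it follows from \cite[Theorem 19.3]{DFJM} and the inward variation of \cite[Section 22]{DFJM}, which gives $\alpha_j^2\ge Q_j(x)$. Since $L_{ij}(x)$ is a dimensional multiple of $\alpha_i^2\alpha_j^2$, the number $P(x)$ does not depend on the limit. We say that $x$ is \emph{of type} $\{i,j\}$.

\ms\noindent{\bf Case 2.} All the $L_{ij}(x)$ vanish. Then each blow-up limit has at most one nonzero component $V_k$, $0\le k\le m$. If $k\ge1$, then $x\in\Omega$ and $V_k$ is a one-phase minimizer with the weight $Q_k(x)$. This weight is positive, because otherwise $V_k\ge0$ would be harmonic with $V_k(0)=0$.

\ms
Set $P_{ij}(x)=P(x)$ if $x$ is of type $\{i,j\}$, and $P_{ij}(x)=0$ otherwise. Thus $P_{ij}=0$ outside of $\Gamma_i\cap\Gamma_j$. The \emph{pressure} on $v_i$ is $P_i=\sum_{j\ne i}P_{ij}$.

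\begin{lem}\label{press}
{\rm(a)} $|\nabla v_i|^2=Q_i+c_iP_i$ on $\Gamma_i$.

\noindent{\rm(b)} If $y\in B(x,r/2)$ is of type $\{i,j\}$, then
\[
P(y)\le C\alpha_i(y)\alpha_j(y)\le C(\delta_i(x,r)+r)(\delta_j(x,r)+r).
\]
{\rm(c)} $P_i$ is upper semicontinuous on $\mathcal Z$.
\end{lem}

\begin{proof}
(a) is clear for $i=0$. Otherwise, blow up $v_i$ and the test function at $x\in\Gamma_i$. If $x$ is of type $\{i,j\}$ for some $j$, use \eqref{slopes}. If not, $P_i(x)=0$, and there are two cases. If $V_i$ is a nonzero one-phase minimizer, it satisfies $|\nabla V_i|^2=Q_i(x)$ in the viscosity sense \cite[Proposition 7.1]{V}, and its free boundary contains $0$ by Lemma \ref{nondeg}. If $V_i=0$, then $Q_i(x)=0$ by Lemma \ref{nondeg}, and no test function touches $v_i$ from below.

The first inequality in (b) follows from \eqref{slopes}, since $\alpha_0\ge c$ and the slopes are bounded. For the second one we use \cite[Theorem 1.3]{CJK}. It implies that if $w_1,w_2$ are continuous on $B_1$, with $0\le w_k\le1$, $\Delta w_k\ge-1$, and $w_1w_2=0$, then their product $t^{-4}I_1I_2$ at $0$ is at most $C(n)$ for $t\le1/2$. We apply this to the functions $v_k(y+\frac r2\,\cdot)/(Cr(\delta_k(x,r)+r))$, $k=i,j$.

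For (c), let $y_k$ be of type $\{i,j\}$, with $y_k\to x$ and $P(y_k)\to P_\infty>0$. Then $L_{ij}(x)\ge\lim L_{ij}(y_k)>0$. So $x$ is of type $\{i,j\}$, and $P(x)\ge P_\infty$ by \eqref{slopes}.
\end{proof}

We end the section with two standard barrier estimates.

\begin{lem}\label{barrier}
Let $U\ge0$ be continuous in $B_1$, with $|\Delta U|\le\kappa$ in $D=\{U>0\}$.

\noindent{\rm(a)} Let $z\in D$, $d=\dist(z,\p D)$, and $\overline B(z,d)\subset B_1$. If $|\nabla U|^2\le A$ at a point of $\p D\cap\p B(z,d)$, then $U(z)\le Cd(A^{1/2}+\kappa d)$.

\noindent{\rm(b)} Let $U$ be $\e$-flat in $B_1$, with $\e+\kappa$ small. If $|\nabla U|^2\le A$ on $\p D$, then $A\ge1-C(\e+\kappa)$. If $|\nabla U|^2\ge A$ on $\p D$, then $A\le1+C(\e+\kappa)$.
\end{lem}

\begin{proof}
For (a), use Harnack's inequality in $B(z,d/2)$ and Hopf's radial barrier in $B(z,d)\sm B(z,d/2)$.

For (b), let $\nu=e_n$, $h=|x'|^2+x_n-nx_n^2$, and $M=C_1(\e+\kappa)$ with $C_1$ large. Minimize $U-x_n+Mh$ on the part of $\overline D$ that lies in the cylinder $\{|x'|\le\frac12,|x_n|\le\frac1{2n}\}$, and call the minimum $t$. The function is strictly superharmonic in $D$. It is at least $cM-\e$ on the boundary of the cylinder, and at most $2\e$ at a point of $\p D$ on the axis. So the minimum is reached on $\p D$, inside the cylinder. As $\varphi=x_n-Mh+t$ increases with $x_n$, $\varphi_+$ touches $U$ from below there, and $1-CM\le A$. For the other inequality, maximize $U-x_n-Mh$.
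\end{proof}

\section{A linear approximation for two flat phases}\label{s3}

In this section we leave the minimizer aside, and the constants depend only on $n$. Set $\sigma_1=1$ and $\sigma_2=-1$. We are given numbers $p\ge0$ and $a_1,a_2\ge0$ with $a_1+a_2=1$, and continuous functions $U_1,U_2\ge0$ on $B_2$ such that the sets $D_k=\{U_k>0\}$ are disjoint. We are also given a function $P\ge0$ on $\p D_1\cup\p D_2$, which vanishes outside of $\p D_1\cap\p D_2$. We assume that in $B_2$,
\begin{equation}\label{model}
\begin{gathered}
(\sigma_kx_n-\e)_+\le U_k\le(\sigma_kx_n+\e)_+,\qquad|\Delta U_k|\le\kappa\ \text{ in }D_k,\\
1+a_k(P-p)-\kappa\le|\nabla U_k|^2\le1+a_k(P-p)+\kappa\ \text{ on }\p D_k.
\end{gathered}
\end{equation}
For $x\in\overline D_k$, set
\[
Y_k(x)=(x',U_k(x)),\qquad w_k(x)=U_k(x)-\sigma_kx_n.
\]
Then $|w_k|\le\e$. The map $Y_k$ need not be injective, but its image contains $\overline{B_1^+}$.

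The linear problem asks for harmonic functions $H_1,H_2$ on $B_1^+$, of class $C^1$ up to $B_1'$, and a function $\Pi$ such that, with $T=H_1+H_2$,
\begin{equation}\label{lin}
2\p_nH_k=a_k(\Pi-p),\qquad\Pi\ge0,\qquad T\le0,\qquad\Pi\,T=0\qquad\text{on }B_1'.
\end{equation}
Set $S=a_2H_1-a_1H_2$, so that $H_1=a_1T+S$ and $H_2=a_2T-S$. Then \eqref{lin} says that $\p_nS=0$ on $B_1'$, and that $w=-T-py_n/2$ solves the Signorini problem: $w\ge0$, $\p_nw\le0$, and $w\,\p_nw=0$ on $B_1'$. We use two facts about such a $w$. Its $C^{1,1/2}$ norm on $B_{1/2}^+$ is at most $C\sup|w|$ \cite{AtC}. Its frequency is monotone \cite{ACS}, which means that the average of $w^2$ on the half sphere of radius $t$ is a log-convex function of $\log t$.

Notice that the even extensions of $|S|$ and $|T|$ are subharmonic. Indeed $T_+$ vanishes on $B_1'$, and $\p_nT=-p/2\le0$ at the points of $B_1'$ where $T<0$.

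\begin{lem}\label{linlem}
Let $H$ solve \eqref{lin}, with $|H_k|\le\Lambda$. If $p\ge C\Lambda$, then $T=0$ on $B'_{3/4}$. For all $p\ge0$, $\|H_k\|_{C^{1,1/2}(B^+_{1/2})}\le C\Lambda$.
\end{lem}

\begin{proof}
Suppose that $T(z)<0$ for some $z\in B'_{3/4}$. The harmonic function
\[
T+128\Lambda\big(|y'-z'|^2+ny_n-(n-1)y_n^2\big)
\]
is nonnegative on the spherical part of the boundary of $z+B^+_{1/8}$. So it has a negative minimum on the flat part, at a point where $T<0$. Its $y_n$-derivative there is $128n\Lambda-p/2$, and so $p\le256n\Lambda$. This proves the first claim. The second one follows by odd reflection of $T$ when $p\ge C\Lambda$, and from \cite{AtC} otherwise.
\end{proof}

\begin{pro}\label{approx}
There is $\tau_0>0$ with the following property. If \eqref{model} holds, with $\e\le\tau^{11}$ and $\kappa\le\tau^2\e$ for some $\tau\le\tau_0$, then \eqref{lin} has a solution such that $|H_k|\le C\e$ and
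\begin{equation}\label{appr}
|w_k(x)-H_k(Y_k(x))|\le C\tau\e\quad\text{when }x\in\overline D_k\text{ and }|Y_k(x)|\le1/2.
\end{equation}
\end{pro}

\begin{proof}
We first choose $H$. By interior estimates, $G_k(y)=U_k(y',\sigma_ky_n)-y_n$ satisfies $|G_k|\le\e$ and $|\nabla G_k|\le C\e/\tau$ on $B_{3/2}\cap\{y_n\ge\tau\}$. Set $b_k=\chi(y_n/\tau)G_k$, where $\chi$ is a smooth cut-off with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,+\infty)$. Let $H$ be the variational solution of \eqref{lin} with the values $b_k$ on the upper unit half sphere.

The functions $|S|$ and $|T|$ are at most the Poisson integral of the even extension of $|b_1|+|b_2|$. Hence $|H_k|\le C\e$. Since the $b_k$ vanish for $y_n\le\tau$, we also get that $|H_k(y)|\le C\e(1-|y|)/\tau$ on $B_1'$. So, if $\xi$ lies on the half sphere, $|H_k(y)-b_k(\xi)|\le C\e\min(1,|y-\xi|/\tau)$ on the whole boundary of $B_1^+$. On the half space $\{y\cdot\xi<1\}$ there is a harmonic function comparable to $|y-\xi|^{1/2}$. We compare with it and get that
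\begin{equation}\label{bdry}
|H_k(y)-b_k(\xi)|\le C\e\big(|y-\xi|/\tau\big)^{1/2}\quad\text{for }y\in B_1^+.
\end{equation}

Set $s=\tau^3$. Let $Z_0$ be the Poisson integral on $B_1$ of the characteristic function of $\{|\xi_n|\le6\tau\}$. It is even in $y_n$, $Z_0\le C\tau$ on $\overline B_{1/2}$, and $Z_0\ge c$ on $\p B_{1-s}\cap\{|y_n|\le3\tau\}$. Set
\[
Z=A\e(\tau+Z_0)+\e\tau\big(2-y_n-y_n^{3/2}\big).
\]
We claim that if the constant $A$ is large enough,
\begin{equation}\label{cap}
|w_k(x)-H_k(y)|\le Z(y)\quad\text{when }y=Y_k(x)\in\p B_{1-s}.
\end{equation}
If $y_n\le3\tau$, this holds because $Z_0(y)\ge c$. Otherwise $w_k(x)=G_k(x',\sigma_kx_n)$, which is within $C\e(\e+s)/\tau$ of $b_k(y/|y|)$. Then \eqref{bdry} bounds the left-hand side of \eqref{cap} by $C\tau\e$.

Let $t$ be the maximum of $\sigma_k\big(w_k(x)-H_k(Y_k(x))\big)-Z(Y_k(x))$, for $k\in\{1,2\}$ and $x\in\overline D_k$ such that $|Y_k(x)|\le1-s$. It is enough to prove that $t\le0$. Indeed this gives half of \eqref{appr}, and the other half follows by exchanging the two phases.

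So suppose that $t>0$, and set $\varphi_k=H_k+\sigma_k(Z+t)$. Then
\begin{equation}\label{order}
w_1\le\varphi_1\circ Y_1,\qquad w_2\ge\varphi_2\circ Y_2,\qquad\varphi_1+\varphi_2=T.
\end{equation}
Say that $k$ \emph{touches at} $\bar x\in\overline D_k$ if $\bar y=Y_k(\bar x)\in\overline B_{1-s}$ and $w_k(\bar x)=\varphi_k(\bar y)$. This happens for some $k$ and $\bar x$, and then $|\bar y|<1-s$ by \eqref{cap}. Lemma \ref{linlem}, applied in balls of radius $s$, and interior estimates give
\[
|\nabla\varphi_k|\le C\e s^{-1},\qquad|\nabla^2\varphi_k|\le C\e s^{-2}y_n^{-1/2}\qquad\text{on }B^+_{1-s}.
\]
Extend $\varphi_k$ in a $C^1$ way across $B_1'$, and define $\Psi$ near $\bar x$ by the implicit relation $\Psi=\sigma_kx_n+\varphi_k(x',\Psi)$. Since $y_n-\varphi_k(y)$ increases with $y_n$, \eqref{order} says that $\sigma_k(U_k-\Psi)\le0$ on $\overline D_k$ near $\bar x$, with equality at $\bar x$.

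First suppose that $\bar y_n>0$. We differentiate the implicit relation twice, use the fact that $\e^2s^{-3}\le\e\tau^2$, and get that
\[
\Delta\Psi=\Delta\varphi_k+O\big(|\nabla\varphi_k||\nabla^2\varphi_k|\big)=\big(-\tfrac34\sigma_k\e\tau+O(\e\tau^2)\big)y_n^{-1/2}.
\]
Then $\sigma_k(U_k-\Psi)$ is strictly subharmonic near $\bar x$, and cannot have a maximum there.

So $\bar y_n=0$, $\bar x\in\p D_k$, and
\[
|\nabla\Psi(\bar x)|^2=\frac{1+|\nabla'\varphi_k|^2}{(1-\p_n\varphi_k)^2}=1+a_k(\Pi(\bar y)-p)-2\sigma_k\e\tau+O(\e\tau^2).
\]
If $k=1$, $\Psi_+$ touches $U_1$ from above. If $k=2$, $\Psi_+$ touches $U_2$ from below, because of the following remark:
\begin{equation}\label{down}
\text{if }|x'|<1-s\text{ and }x\notin\overline D_2,\text{ then }x_n>\varphi_2(x',0).
\end{equation}
To check it, go down from $x$ to the first point $\tilde x$ of $\overline D_2$, and notice that $x_n>\tilde x_n=w_2(\tilde x)\ge\varphi_2(x',0)$. We may now use \eqref{model}, and we get that
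\begin{equation}\label{two}
P(\bar x)<\Pi(\bar y)\ \text{ if $1$ touches at }\bar x,\qquad P(\bar x)>\Pi(\bar y)\ \text{ if $2$ touches at }\bar x.
\end{equation}

Suppose that $1$ touches at $\bar x$. Then $\Pi(\bar y)>0$, so $T(\bar y)=0$ and $\varphi_2(\bar y)=-\varphi_1(\bar y)=\bar x_n$. By \eqref{down}, $\bar x\in\overline D_2$, hence $\bar x\in\p D_2$, and $2$ also touches at $\bar x$. Suppose instead that $2$ touches at $\bar x$. Then $P(\bar x)>0$, so $\bar x\in\p D_1$, and
\[
-\bar x_n=w_1(\bar x)\le\varphi_1(\bar y)\le-\varphi_2(\bar y)=-\bar x_n.
\]
Thus $1$ also touches at $\bar x$. In both cases \eqref{two} gives a contradiction.
\end{proof}

We deduce two statements of improvement of flatness. The second one is a form of De Silva's lemma \cite{D}.

\begin{lem}\label{improve}
{\rm(a)} Keep the assumptions of Proposition \ref{approx}, and suppose that $0\in\p D_1\cap\p D_2$ and $\tau\le\rho\le1/8$. Then we can find $p'\ge0$ and $\nu$, with $|p'-p|+|\nu-e_n|\le C\e$, such that $(1+a_k(p'-p))^{-1/2}U_k$ is $C\e(\rho^{1/2}+\tau^{1/3}/\rho)$-flat in $B_\rho$ in the direction $\sigma_k\nu$.

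\noindent{\rm(b)} There are small constants $\rho$ and $c$ with the following property. Let $U$ be continuous and $\e$-flat in $B_1$ in the direction $e_n$, with $\e\le c$ and $0\in\p\{U>0\}$. Suppose that $|\Delta U|\le c\e$ in $\{U>0\}$, and $1-c\e\le|\nabla U|^2\le1+c\e$ on $\p\{U>0\}$. Then $U$ is $\rho^{1/2}\e$-flat in $B_\rho$, in a direction $\nu$ such that $|\nu-e_n|\le C\e$.
\end{lem}

\begin{proof}
(a) Since $w_k(0)=0$, \eqref{appr} gives $|H_k(0)|\le C\tau\e$. Now $T\le0$ on $B_1'$ and its $C^{1,1/2}$ norm is at most $C\e$. Testing at $|y'|=\tau^{2/3}$, we get that $|\nabla'T(0)|\le C\e\tau^{1/3}$. Set $p'=\Pi(0)$ and $\xi=\nabla'S(0)$. By \eqref{appr} and Taylor's formula,
\[
U_k(x)=\sigma_k(x_n+\xi\cdot x')+\tfrac12a_k(p'-p)\,U_k(x)+O\big(\e(\rho^{3/2}+\tau^{1/3})\big)\quad\text{on }\overline D_k\cap B_\rho.
\]
Take $\nu=(\xi,1)/|(\xi,1)|$. We get the announced bounds on $\overline D_k\cap B_\rho$. They confine $\p D_k\cap B_\rho$ to a thin strip. The part of $B_\rho$ on the positive side of this strip is connected and meets $D_k$, so it lies in $D_k$. The flatness follows.

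(b) Let $U_1=2U(\cdot/2)$ and $U_2=(-x_n-4\e)_+$, with $a_1=1$ and $P=p=0$. Then \eqref{model} holds with $4\e$ in place of $\e$. By \eqref{appr}, $T<0$ on $B'_{1/2}$ if $\tau$ is small. So $\p_nH_1=0$ there, and $H_1(y)=\xi\cdot y'+O(\e(\tau+|y|^2))$. As before, $U$ is $C\e(\rho+\tau/\rho)$-flat in $B_\rho$. We choose $\rho$, then $\tau$, then $c$.
\end{proof}

\section{The pressure between two flat phases}\label{s4}

We return to the minimizer and fix two different indices $i,j\in\{0,\dots,m\}$. For $x\in\mathcal Z$, we say that $(i,j)$ is \emph{$\e$-flat in $B(x,r)$, with the parameters $(p,\nu)$}, when the following holds. We have $p\ge0$, the numbers $\alpha_k=(Q_k(x)+c_kp)^{1/2}$, $k=i,j$, are positive, and $v_i/\alpha_i$ and $v_j/\alpha_j$ are $\e$-flat in $B(x,r)$ in the directions $\nu$ and $-\nu$. We then define $\beta>0$ and the error $E$ by
\[
\frac1{\beta^2}=\frac{c_i}{\alpha_i^2}+\frac{c_j}{\alpha_j^2},\qquad E(x,r)=\frac{r^\theta}{\beta^2}+\frac1\beta\max_{l\ne i,j}\delta_l(x,r).
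\]
When $\e\le1/2$, the Lipschitz bound gives $\alpha_k\le C$. Then $\beta\le C\alpha_k$ for $k=i,j$, and $r/\beta\le CE$. Also, one of the two indices satisfies $c_k=1$ and $\alpha_k\le2\beta$; we call it the \emph{small} index.

\begin{pro}\label{pair}
There is $\e_0>0$ such that if $(i,j)$ is $\e_0$-flat in $B(x,r)$ and $E(x,r)\le\e_0$, then for $y,\tilde y\in(\Gamma_i\cup\Gamma_j)\cap B(x,r/16)$,
\begin{equation}\label{hold}
P_{ij}(y)\le C\beta^2\qquad\text{and}\qquad|P_{ij}(y)-P_{ij}(\tilde y)|\le C\beta^2\big(|y-\tilde y|/r\big)^\gamma.
\end{equation}
\end{pro}

It will be essential that $\e_0$ and $C$ do not depend on $\beta$.

Let us first connect this with Section \ref{s3}. Suppose that $(i,j)$ is $\e$-flat in $B(x,r)$, with $\e\le1/2$ and $E=E(x,r)\le1$. By Lemma \ref{press}(a), for $k=i,j$,
\begin{equation}\label{norm}
\Big|\nabla\frac{v_k}{\alpha_k}\Big|^2=1+\frac{c_k}{\alpha_k^2}(P_{ij}-p)+O(E)\quad\text{on }\Gamma_k\cap B(x,r/2).
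\end{equation}
Indeed $Q_k$ varies by $O(r^\theta)$. At a point of type $\{k,l\}$, with $l\ne i,j$, Lemma \ref{press}(b) gives $P\le C(\alpha_k+r)(\delta_l(x,r)+r)\le C\alpha_k^2E$. So, after a rotation, the two functions $4v_k(x+\frac r4\,\cdot)/(\alpha_kr)$ satisfy \eqref{model}. The flatness is $4\e$, $\kappa=CE$, the coefficients are $c_k\beta^2/\alpha_k^2$, and $P$ and $p$ are replaced with $P_{ij}/\beta^2$ and $p/\beta^2$.

\begin{lem}\label{decay}
Let $0<\gamma'<1/2$, with $\gamma'\le\theta$. Suppose that $(i,j)$ is $\e$-flat in $B(x,r)$ with the parameters $(p,\nu)$, and that $\eta=\e+E(x,r)$ is small enough, depending on $\gamma'$. Then every point $z$ of
\[
K=\Gamma_i\cap\Gamma_j\cap B(x,r/2)
\]
is of type $\{i,j\}$, and $|P(z)-p|\le C\eta\beta^2$. Moreover there is a direction $\nu(z)$ such that, for $s\le r/2$, $(i,j)$ is $C\eta(s/r)^{\gamma'}$-flat in $B(z,s)$ with the parameters $(P(z),\nu(z))$, and $E(z,s)\le C\eta(s/r)^\theta$. Here $C$ depends on $\gamma'$.
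\end{lem}

\begin{proof}
If $(i,j)$ is $\e_1$-flat in $B(z,s)$, the other phases live in a strip of width $2\e_1s$. For a suitable constant $\e_1$, the mean value inequality then gives $\delta_l(z,s/2)\le\frac14\delta_l(z,s)+Cs$. Suppose that the pair is $\e_1$-flat around $z$ at all scales between $s$ and $r/2$, and that $\beta$ stays within a factor $2$ of its initial value. Then $\delta_l(z,s)\le C(s/r)\delta_l(x,r)+Cs$, and so
\begin{equation}\label{err}
E(z,s)\le C\eta(s/r)^\theta.
\end{equation}

Choose $\rho$, and then $\tau$, so small that Lemma \ref{improve}(a) multiplies the flatness by at most $\rho^{\gamma'}$ when we go from $B(z,s)$ to $B(z,\rho s)$. Set $s_k=\rho^kr/2$ and $\e_k=A\eta\rho^{k\gamma'}$, with $A$ large compared to $\tau^{-2}$. We show by induction that $(i,j)$ is $\e_k$-flat in $B(z,s_k)$, with some parameters $(p_k,\nu_k)$.

This holds for $k=0$, with $(p_0,\nu_0)=(p,\nu)$, because $z$ lies in the initial strip and moving the center multiplies the slopes by $1+O(\eta)$. If it holds up to $k$ and $\eta$ is small, then \eqref{err} holds at the scale $s_k$. Since $\gamma'\le\theta$, the assumptions of Proposition \ref{approx} are satisfied. Lemma \ref{improve}(a) gives the next step, with
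\[
|p_{k+1}-p_k|\le C\e_k\beta^2,\qquad|\nu_{k+1}-\nu_k|\le C\e_k.
\]
In particular the slopes stay within a factor $1+C\eta$ of their initial values.

The parameters converge geometrically, and we get the announced flatness with their limits. So the blow-up limit at $z$ is a pair of planes, $z$ is of type $\{i,j\}$, and $\lim p_k=P(z)$ by \eqref{slopes}.
\end{proof}

From now on we keep the assumptions of Proposition \ref{pair}, with $\e_0$ so small that Lemma \ref{decay} applies with $\gamma'=\theta$ if $\theta<1/2$, and with $\gamma'=1/4$ otherwise. For $z\in K$, let $\e(z,s)$ be the smallest flatness of $(i,j)$ in $B(z,s)$ with the parameters $(P(z),\nu(z))$. When $\theta>1/2$, we can apply the lemma again in a small ball $B(z,c(\gamma')r)$, and we get that
\begin{equation}\label{allg}
\e(z,s)\le C(\gamma')(s/r)^{\gamma'}\quad\text{for every }\gamma'<1/2.
\end{equation}
The next lemma removes the loss.

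\begin{lem}\label{end}
Let $\theta>1/2$, $z\in K$, and $d\le r/2$. Suppose that $P(z)=0$, or that $\Gamma_i$ and $\Gamma_j$ coincide in $B(z,d)$. If $\e(z,d)\le A(d/r)^{1/2}$, then $\e(z,s)\le C(A)(s/r)^{1/2}$ for $s\le d$.
\end{lem}

\begin{proof}
Take coordinates with origin $z$, unit of length $r$, and $\nu(z)=e_n$. Let $U_1$ and $U_2$ be the two phases, divided by their slopes at $z$. The coefficients $a_k$ and the number $p$ in \eqref{model} are then the same at all scales.

Pick $\omega\in(0,1/50]$ with $3\omega\le\theta-\frac12$, and set $\gamma'=(1-\omega)/2$. At the scale $t$, \eqref{model} holds with $\e=Ct^{\gamma'}$ and $\kappa=Ct^\theta$. So for $t$ small we can apply Proposition \ref{approx} with $\tau=t^\omega$.

If $P(z)=0$, then $p=0$, and $-T$ solves the Signorini problem. In the other case the two free boundaries coincide, so \eqref{model} still holds when we add the same large constant to $P$ and $p$. We do this, and Lemma \ref{linlem} says that $T$ vanishes on the flat part of the half ball where \eqref{appr} holds. In both cases, the average of $T^2$ on half spheres is log-convex in $\log t$. The same is true for $S^2$, and sums of log-convex functions are log-convex.

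Set $t_k=2^{-k}cd/r$, with $c$ a small constant. We have obtained solutions $H^k=(H^k_1,H^k_2)$ of the linear problem, defined near $\overline{B^+_{t_k}}$, such that
\begin{equation}\label{chain}
|w_l-H_l^k\circ Y_l|\le Ct_k^{3/2+\omega/2}\quad\text{where }|Y_l|\le t_k,\quad l=1,2.
\end{equation}
Let $M_k(t)^2$ be the average of $S^2+T^2$, for $H^k$, on the half sphere of radius $t$. Then $\log(1+t^{-3/2}M_k(t))$ is a convex function of $\log t$ for $t\le t_k$. Since the maps $Y_l$ are onto, \eqref{chain} shows that $H^{k+1}$ and $H^{k+2}$ are within $Ct_k^{3/2+\omega/2}$ of $H^k$ on $\overline{B^+_{t_{k+1}}}$ and $\overline{B^+_{t_{k+2}}}$ respectively. So the numbers $\ell_k=\log(1+t_k^{-3/2}M_k(t_k))$ satisfy
\[
\ell_{k+2}-\ell_{k+1}\ge\ell_{k+1}-\ell_k-Ct_k^{\omega/2}.
\]
On the other hand, \eqref{allg} and \eqref{chain} show that $\limsup\ell_k/k\le0$. This forces $\ell_{k+1}-\ell_k\le C\sum_{h\ge k}t_h^{\omega/2}$, because otherwise all the later differences would be larger than a fixed positive number. Hence $\ell_k\le\ell_0+C$. By assumption and \eqref{chain}, $\ell_0\le C(A)$.

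Thus $M_k(t_k)\le C(A)t_k^{3/2}$. Since $|S|$ and $|T|$ are subharmonic, $|H^k|\le C(A)t_k^{3/2}$ on $B^+_{t_k/2}$. The lemma follows from \eqref{chain}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pair}]
The first bound in \eqref{hold} follows from Lemma \ref{decay}, since $p\le4\beta^2$. For the second one we may assume that $K$ meets $B(x,r/16)$. Let $k$ be the small index.

Let $z,\tilde z\in K$, with $d=|z-\tilde z|\le r/4$. We compute $\sup_{B(z,d)}v_k$ with the flatness at $z$ and then with the flatness at $\tilde z$. This compares the two slopes, and by \eqref{slopes} it yields
\begin{equation}\label{comp}
|P(z)-P(\tilde z)|\le C\beta^2\big(\e(z,d)+\e(\tilde z,2d)+(d/r)^\theta\big).
\end{equation}
In particular $P$ is continuous on $K$. Set $K_0=\{z\in K\,;\,P(z)=0\}$.

Call $y$ a \emph{free point} if it lies on exactly one of $\Gamma_i$ and $\Gamma_j$. We claim that
\begin{equation}\label{free}
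\text{if $y\in B(x,r/8)$ is free, a closest point $z_0\in\Gamma_i\cap\Gamma_j$ lies in $K_0$.}
\end{equation}
Indeed $d=|y-z_0|<3r/16$, so $z_0\in K$. Since $y$ lies in a thin strip around the plane at $z_0$, there is a unit vector $e\perp\nu(z_0)$ with $e\cdot(y-z_0)\ge d/2$. For $t$ small, the ball $B(z_0+te,t/4)$ is contained in $B(y,d)$, so $P_{ij}=0$ there. In this ball $v_k/\alpha_k(z_0)$ is $o(1)$-flat when $t\to0$. By \eqref{norm}, its squared slope is at most $1-P(z_0)/\alpha_k(z_0)^2+o(1)$. Lemma \ref{barrier}(b) gives $P(z_0)=0$, as claimed.

Next we show that
\begin{equation}\label{goal}
\e(z,s)\le C(s/r)^\gamma\quad\text{for }s\le r/2\text{ and }z\in K_0\cup(K\cap B(x,r/16)).
\end{equation}
If $\theta<1/2$ this is Lemma \ref{decay}, so let $\theta>1/2$. For $z\in K_0$, use Lemma \ref{end} with $d=r/2$. For the other points $z$, set $d=\min(\dist(z,K_0),cr)>0$, with $c$ small. By \eqref{free}, every free point $y\in B(z,r/16)$ satisfies $\dist(z,K_0)\le2|y-z|$. So $\Gamma_i$ and $\Gamma_j$ coincide in $B(z,d/2)$. By Lemma \ref{end}, it is enough to check \eqref{goal} for $s\ge d/2$, and we may assume that $s<cr/2$. Then there is a point $z_0\in K_0$ with $|z-z_0|<4s$. In $B(z_0,8s)$, the flatness and the error are both at most $C(s/r)^{1/2}$, which is small. We apply Lemma \ref{decay} in that ball and get \eqref{goal}.

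We can now prove \eqref{hold}. If $y,\tilde y\in K$, use \eqref{comp} and \eqref{goal}. If $y\in K$ and $\tilde y$ is free, \eqref{free} gives $z_0\in K_0$ with $|y-z_0|\le2|y-\tilde y|$, and we apply \eqref{comp} and \eqref{goal} to $y$ and $z_0$. If both points are free, $P_{ij}$ vanishes at both.
\end{proof}

\section{Small phases next to a flat one}\label{s5}

Call $x\in\Gamma_j$, $j\ge1$, a \emph{planar point} if some blow-up limit at $x$ has $V_j=\alpha(y\cdot\nu)_+$ with $\alpha>0$. Then $\alpha^2=Q_j(x)+P_j(x)$, and the flatness of $v_j/\alpha$ in $B(x,r_k)$ tends to $0$ along the blow-up sequence. For the vanishing of $v_j$ on the negative side, use the opposite phase in Case 1, and Lemma \ref{nondeg} in Case 2. The goal of this section is the following result, which we state for $j=1$.

\begin{pro}\label{holder}
If $x_0\in\Gamma_1$ is a planar point, then $P_1$ is of class $C^{0,\gamma}$ on $\Gamma_1$ near $x_0$.
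\end{pro}

Suppose first that $P_1(x_0)>0$, so that $x_0$ is of type $\{1,j\}$ for some $j$. Proposition \ref{pair} applies in a small ball around $x_0$. Hence $P_{1j}$ is $C^{0,\gamma}$ and positive on $\Gamma_1$ near $x_0$, and $P_1=P_{1j}$ there. So we are left with the case when
\begin{equation}\label{zero}
x_0\in\Gamma_1,\qquad P_1(x_0)=0,\qquad\alpha:=Q_1(x_0)^{1/2}>0.
\end{equation}
The constants may now depend on $x_0$.

\begin{lem}\label{reif}
Assume \eqref{zero}. For each small $\eta>0$ there is $R>0$ with the following property. If $x\in\Gamma_1\cap B(x_0,R)$, $r\le R$, and $v_1/\alpha$ is $\eta$-flat in $B(x,r)$, then it is $C\eta$-flat in $B(x,s)$, in some direction, for every $s\le r$. Moreover $x$ is planar.
\end{lem}

\begin{proof}
By Lemma \ref{press}(a) and (c), the squared slope of $v_1/\alpha$ is within $c\eta$ of $1$ on $\Gamma_1\cap B(x_0,2R)$ if $R$ is small. So we can iterate Lemma \ref{improve}(b), keeping the flatness $\eta$ at each step. This gives the first statement.

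Since $Q_1(x)>0$, Lemma \ref{nondeg} shows that $V_1\ne0$ for every blow-up limit at $x$. In Case 1, $x$ is planar. In Case 2, $Q_1(x)^{-1/2}V_1$ is a one-phase minimizer which is $C\eta$-flat in every ball centered at $0$. We iterate Lemma \ref{improve}(b), starting from larger and larger balls, and find that it is of the form $(y\cdot\nu)_+$.
\end{proof}

In the rest of the section, $x_0$ is a planar point that satisfies \eqref{zero}. By Lemma \ref{reif},
\begin{equation}\label{vanish}
\text{the flatness of $v_1/\alpha$ in $B(x,r)$ tends to $0$ when $r\to0$ and $x\to x_0$ in $\Gamma_1$.}
\end{equation}
So all the other phases must share about half of the space. This implies that only one of them can be large.

\begin{lem}\label{prod}
If $x\in\Gamma_1$ is close to $x_0$, $r$ is small, and $j,l\ne1$ are different, then $\delta_j(x,r)\,\delta_l(x,r)\le Cr^{1/2}$.
\end{lem}

\begin{proof}
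By \eqref{vanish}, $s_j(t)+s_l(t)\le9/16$ for $t$ smaller than some $R$. Then $\psi(s_j)+\psi(s_l)\ge2\psi(9/32)\ge11/4$. By \eqref{acf}, $(t^{-11/2}I_jI_l)'\ge-Ct^{-3/2}$. We integrate from $t$ to $R$ and get that $I_j(t)I_l(t)\le Ct^5$. Since $v_j$ vanishes on a third of $B(x,2r)$, the mean value and Poincar\'e inequalities give $\delta_j(x,r)\le Cr^{-1}I_j(2r)^{1/2}+Cr$. The same holds for $l$, and the lemma follows.
\end{proof}

\begin{lem}\label{dich}
Let $j\ge2$. There are small constants $R$, $\delta_*$, $\rho_*$ and a large constant $M$ with the following property. Suppose that $x\in\Gamma_1\cap B(x_0,R)$, $r\le R$, and that $\delta=\delta_j(x,r)$ satisfies $Mr^\gamma\le\delta^2\le\delta_*^2$. Then there is $\rho\in[\rho_*,1/2]$ such that either $\delta_j(x,\rho r)\le\rho\delta$, or $(1,j)$ satisfies the assumptions of Proposition \ref{pair} in $B(x,\rho r)$.
\end{lem}

\begin{proof}
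Otherwise, we have counterexamples $x_k$, $r_k$, $\delta^{(k)}$ with $R=\delta_*=\rho_*=1/k$ and $M=k$. We drop the index $k$ from $x$, $r$, and $\delta$, and all limits are for $k\to+\infty$. Then $r^\theta=o(\delta^2)$ and $r=o(\delta)$. By Lemma \ref{prod},
\begin{equation}\label{others}
\delta_l(x,r)\le Cr^{1/2}/\delta=o(\delta)\quad\text{for }l\ne1,j.
\end{equation}
After a rotation, $v_1/\alpha$ is $\eta_k$-flat in $B(x,r)$ in the direction $e_n$, with $\eta_k\to0$. Set $w_k(y)=v_j(x+ry)/(r\delta)$. In $B_1$ we have that $0\le w_k\le1$, $w_k=0$ for $y_n>\eta_k$, and $\Delta w_k=o(1)$ on $\{w_k>0\}$. Also $w_k(0)=0$.

We may assume that $Q_j(x)/\delta^2$ has a limit $\mu\in[0,+\infty]$. If $\mu=+\infty$, Lemma \ref{nondeg} shows that $w_k=0$ on $B_{1/2}$ for $k$ large, and the first alternative holds. So $\mu$ is finite.

Consider the points of $\Gamma_j\cap B(x,r/2)$. At those of type $\{j,l\}$, $l\ne1$, Lemma \ref{press}(b) and \eqref{others} give $P=o(\delta^2)$. At those of type $\{1,j\}$, it gives $\alpha_1\alpha_j\le C\delta$, and since $\alpha_1\ge c$, we get that $P\le\alpha_j^2\le C\delta^2$. The second type only occurs on $\Gamma_1$. Therefore, on $\p\{w_k>0\}\cap B_{1/2}$,
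\begin{equation}\label{wk}
\mu-o(1)\le|\nabla w_k|^2\le C,\qquad\text{and}\qquad|\nabla w_k|^2\le\mu+o(1)\ \text{ where }y_n<-\eta_k.
\end{equation}
By Lemma \ref{barrier}(a) and interior estimates, the $w_k$ are uniformly Lipschitz on $B_{1/8}$. A subsequence converges uniformly to a Lipschitz function $w\ge0$, which is harmonic where it is positive and vanishes for $y_n\ge0$. Such a function has an expansion
\[
w(y)=b\,(y_n)_-+o(|y|),\quad\text{with }b\ge0;
\]
see \cite[Lemma 11.17]{CS}. We distinguish three cases.

If $b=0$ and $\mu>0$, Lemma \ref{nondeg} shows that $w_k=0$ on a fixed ball $B_\rho$ for $k$ large. The first alternative holds.

Next let $b=\mu=0$. Let $z$ be a point of the open lower half of $B_{1/8}$ with $w(z)>0$, and suppose that $w$ vanishes somewhere in a ball $B(z,d)$ such that $B(z,3d)$ is contained in this half ball. By Harnack's inequality, $w_k$ vanishes somewhere in $B(z,2d)$ for $k$ large. Then \eqref{wk} and Lemma \ref{barrier}(a) give $w_k(z)=o(1)$, a contradiction. So $w$ is either positive or identically zero on the lower half ball. Since $b=0$, Hopf's lemma excludes the first possibility. Thus $w=0$, and the first alternative holds with $\rho=1/16$.

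Finally let $b>0$. Given $\e>0$, we can fix $\rho$ so small that $w_k/b$ is $\e$-flat in $B_\rho$, in the direction $-e_n$, for $k$ large. By \eqref{wk} and Lemma \ref{barrier}(b), $\mu\le b^2(1+C\e)$. As $\e$ is arbitrary, $\mu\le b^2$. Set $p=(b^2\delta^2-Q_j(x))_+$. The corresponding slopes satisfy $\alpha_j/\delta\to b$, and $\alpha_1\to\alpha$ because $\delta\to0$. So $(1,j)$ is $2\e$-flat in $B(x,\rho r)$ for $k$ large. Also $\beta/\delta\to b$, and so $E(x,\rho r)\to0$ by \eqref{others}. With $\e=\e_0/2$ we get the second alternative.

In all cases we found a suitable $\rho$, independent of $k$. This is the desired contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{holder}]
It is enough to treat each $P_{1j}$ separately. If $x_0$ is of type $\{1,j\}$, we apply Proposition \ref{pair} in a small ball around $x_0$. Otherwise, since $V_1\ne0$ for every blow-up limit at $x_0$, we have that $\delta_j(x_0,r)\to0$. If $j=0$, this means that $x_0\in\Omega$, and $P_{10}=0$ near $x_0$. So let $j\ge2$.

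Fix $s_0\le R$ so small that $8Ms_0^\gamma\le\delta_*^2$ and $2\delta_j(x_0,2s_0)\le\delta_*$. Given $x\in\Gamma_1\cap B(x_0,s_0)$, we construct decreasing radii $s_k$ such that
\begin{equation}\label{inv}
\delta_j(x,s_k)^2\le\delta_*^2\,(s_k/s_0)^\gamma.
\end{equation}
This holds for $k=0$. If $\delta_j(x,s_k)^2<Ms_k^\gamma$, we take $s_{k+1}=s_k/2$; then $\delta_j(x,s_{k+1})^2\le8Ms_{k+1}^\gamma$, and \eqref{inv} persists. Otherwise we apply Lemma \ref{dich}. In the first alternative we take $s_{k+1}=\rho s_k$, and \eqref{inv} persists again. In the second one we stop, and set $s=\rho s_k$.

If we never stop, $\delta_j(x,s_k)$ tends to $0$, so $x$ is not of type $\{1,j\}$ and $P_{1j}(x)=0$. If we stop, Proposition \ref{pair} applies in $B(x,s)$, and \eqref{inv} gives
\[
\beta^2\le\alpha_j^2\le4\delta_j(x,s)^2\le Cs^\gamma.
\]
For $y\in\Gamma_1\cap B(x,s/16)$, \eqref{hold} yields $|P_{1j}(x)-P_{1j}(y)|\le C|x-y|^\gamma$. For the other $y\in\Gamma_1$, it yields $P_{1j}(x)\le Cs^\gamma\le C|x-y|^\gamma$.

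So in all cases $P_{1j}(x)-P_{1j}(y)\le C|x-y|^\gamma$. We exchange $x$ and $y$ and get the result.
\end{proof}

\section{Regularity of the free boundaries}\label{s6}

In this section we prove Theorem \ref{main}, say for $j=1$. Let $\Reg_1$ be the set of planar points of $\Gamma_1$. The other points of $\Gamma_1$ go to $\Sing_1$ if $Q_1>0$, and to $\Deg_1$ if $Q_1=0$.

We start with (iii). If $x\in\Deg_1$, the description in Cases 1 and 2 shows that $V_1=0$ for every blow-up limit at $x$. That is, $v_1(y)=o(|y-x|)$.

Next let $x_0\in\Reg_1$. By Proposition \ref{holder}, $q=Q_1+P_1$ is positive and $C^{0,\gamma}$ on $\Gamma_1$ near $x_0$, and $|\nabla v_1|^2=q$ there by Lemma \ref{press}. Fix a small $\eta$, and then a small $R$ such that $v_1/q(x_0)^{1/2}$ is $\eta$-flat in $B(x_0,2R)$, in a direction $\nu_0$. For $x\in\Gamma_1\cap B(x_0,R)$, we iterate Lemma \ref{improve}(b) for $v_1/q(x)^{1/2}$, with the flatness $C\eta\rho^{k\gamma}$ at the scale $\rho^kR$. This is possible because $\gamma\le1/2$ and the errors at the scale $s$ are $O(s^\gamma)$. We find that $v_1/q(x)^{1/2}$ is $C\eta(s/R)^\gamma$-flat in $B(x,s)$ for $s\le R$, in a direction $\nu(x)$ such that $|\nu(x)-\nu_0|\le C\eta$.

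In particular $x$ is planar, so $\Reg_1$ is open. Comparing the estimates at $x$ and $\tilde x$ gives $|\nu(x)-\nu(\tilde x)|\le C|x-\tilde x|^\gamma$. It follows in the usual way that $\Omega_1$ is the region above a $C^{1,\gamma}$ graph near $x_0$. By the Schauder estimates, $v_1$ is $C^{1,\gamma}$ up to the boundary, and $|\nabla v_1|^2=q>0$. This proves (i).

We turn to (ii). The set $\Sing_1$ is closed in $\{Q_1>0\}$ because $\Reg_1$ is open. Let $x\in\Sing_1$. By Lemma \ref{nondeg}, $V_1\ne0$ for every blow-up limit at $x$. Since $x$ is not planar, we are in Case 2, and all the other $V_l$ vanish. Hence $x\in\Omega$, \eqref{zero} holds at $x$, and by Lemma \ref{nondeg} $x$ lies on no set $\Gamma_l\cap\{Q_l>0\}$, $l\ne1$.

Let $V=V_1$ be the blow-up limit at $x$ along a sequence $r_k$; it is a one-phase minimizer. By \cite{AC,We} (see also \cite{V}), its free boundary is smooth outside of a closed set $\Sigma$, which is empty if $n<n^*$, discrete if $n=n^*$, and of dimension at most $n-n^*$ if $n>n^*$. We claim that
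\begin{equation}\label{persist}
\text{if $x_k\in\Sing_1$ and $(x_k-x)/r_k\to y$, then $y\in\Sigma$.}
\end{equation}
Indeed $y\in\p\{V>0\}$ by Lemma \ref{nondeg}. If $y\notin\Sigma$, then $Q_1(x)^{-1/2}V$ is as flat as we want in some ball $B(y,\rho)$. By uniform convergence and Lemma \ref{nondeg}, so is $Q_1(x)^{-1/2}v_1$ in $B(x_k,\rho r_k/2)$ for $k$ large. Then $x_k$ is planar by Lemma \ref{reif}, a contradiction.

If $n<n^*$, we take $x_k=x$ in \eqref{persist} and conclude that $\Sing_1$ is empty. If $n\ge n^*$, we follow Federer's argument. Suppose that $\mathcal H^s(\Sing_1)>0$ for some $s>n-n^*$. Then we can find $x\in\Sing_1$ and $r_k\to0$ such that the Hausdorff content satisfies $\mathcal H^s_\infty(\Sing_1\cap\overline B(x,r_k))\ge cr_k^s$. By \eqref{persist}, any neighborhood of $\Sigma\cap\overline B_1$ contains the rescaled sets for $k$ large. So $\mathcal H^s_\infty(\Sigma)\ge c$, which is false.

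Finally let $n=n^*$. We test \eqref{almost} with the homogeneous extension of degree $1$ of the values of $v=(v_1,\dots,v_m)$ on $\p B(x,r)$. The computation of \cite{We} gives
\[
\frac d{dr}\Big(r^{-n}J_x(v,B(x,r))-r^{-n-1}\int_{\p B(x,r)}|v|^2\Big)\ge r^{-n-2}\int_{\p B(x,r)}|(y-x)\cdot\nabla v-v|^2-Cr^{\theta-1}.
\]
The quantity in parentheses is bounded, so the first term on the right is integrable near $0$, and $V$ is homogeneous of degree $1$. If points $x_k\ne x$ of $\Sing_1$ tend to $x$, we take $r_k=|x_k-x|$. By \eqref{persist}, $\Sigma$ contains a half line, which is impossible. This completes the proof of Theorem \ref{main}, and Corollary \ref{cor} follows.
\qed

\section{Examples}\label{s7}

In this section we prove Theorem \ref{sharp}. We need true minimizers of $J$, and we shall get them from a simple calibration.

\begin{lem}\label{calib}
Let $X_1,\dots,X_N$ be bounded vector fields on $\Omega$, with bounded divergences, and let $h_1,\dots,h_N$ be bounded functions. Take $f_i=0$, $g_i=-2\dv X_i$, and $q_i=|X_i|^2-h_i$. Set $h^*=\max(0,h_1,\dots,h_N)$. Let $(\bu,\W)$ be admissible, and suppose that, almost everywhere, $\nabla u_i=X_i$ and $h_i=h^*$ on $W_i$, and $h^*=0$ on $\Omega\sm\bigcup_iW_i$. Then $(\bu,\W)$ minimizes $J$.
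\end{lem}

\begin{proof}
For any admissible pair, an integration by parts gives
\[
J(\bu',\W')=\sum_i\int_{W_i'}\big(|\nabla u_i'-X_i|^2-h_i\big)\ge-\int_\Omega h^*,
\]
and there is equality for $(\bu,\W)$.
\end{proof}

For (e), write the given open set as $\{w>0\}$, with $w\ge0$ smooth. Take $N=1$, $u_1=w$, $X_1=\nabla w$, and $h_1=|\nabla w|^2$.

For the other examples, let $\chi$ and $\chi_0$ be smooth cut-off functions with values in $[0,1]$ and small supports. We require that $\chi_0=1$ near $0$, and that $\chi=1$ near the support of $\chi_0$.

For (d), take $N=3$ and
\[
w_1=x_2,\qquad w_2=-w_3=-x_1x_2,\qquad Y_1=(0,1),\qquad Y_2=-Y_3=((x_2)_-,-x_1).
\]
Let $W_1$, $W_2$, and $W_3$ be the parts of $\Omega$ that lie in the upper half plane, the lower right quadrant, and the lower left quadrant. Set $u_i=\chi w_i{\bf 1}_{W_i}$, $X_i=\chi Y_i+w_i\nabla\chi$, $h_1=\chi_0x_1^2$, and $h_2=h_3=\chi_0(x_1^2+(x_2)_-^2)$. Lemma \ref{calib} applies, and the $q_i$ are Lipschitz. Near $0$ we have $g_i=0$, $q_1=1-x_1^2$, and $q_2=q_3=0$. Notice that the pressure $P_1=x_1^2$ is not zero.

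For (a), (b), and (c) we use conformal mappings; cusps like the one in (b) are known from \cite{ChS,DSV2}. Write $\zeta=te^{i\phi}$, with $t$ small and $-\pi/4\le\phi\le\pi$, and set $\log(-\zeta)=\log t+i(\phi-\pi)$. In the three cases, we define $G$ and $q$ by
\[
\begin{array}{lll}
\text{(a)}&G=(-\zeta)^\theta,&\log q=2\operatorname{Re}G,\\
\text{(b)}&G=(-\zeta)^{1/2},&\log q=0,\\
\text{(c)}&G=-(-\zeta)^{1/2}\log(-\zeta),\quad&\log q=2t^{1/2}(\pi-\phi)\cos(\phi/2).
\end{array}
\]
Then $q$ is respectively $C^{0,\theta}$, constant, and $C^{0,1/2}$. Moreover $2\operatorname{Re}G-\log q$ is equal to $0$, $2t^{1/2}\sin(\phi/2)$, and $2t^{1/2}\log(1/t)\sin(\phi/2)$. So it is nonnegative for $\phi\ge0$ and nonpositive for $\phi\le0$.

Set $\Phi(\zeta)=\int_0^\zeta e^{-G}$. Since $\Phi'(0)=1$, this map is bilipschitz near $0$. It sends the negative real axis into itself, because $G$ is real there, and its image contains a small closed upper half disk. It sends the positive real axis to a curve in the upper half plane. The tangent to this curve at $\Phi(t)$ makes with the horizontal the angle $-\operatorname{Im}G(t)$, which is
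\begin{equation}\label{angle}
t^\theta\sin(\pi\theta),\qquad t^{1/2},\qquad t^{1/2}\log(1/t)
\end{equation}
in the three cases. On the half disk, set $U=\operatorname{Im}\Phi^{-1}$, and view $q$ as a function of $x=\Phi(\zeta)$. Then $U$ is harmonic, $U\le0$ on the real axis, and $|\nabla U|^2=e^{2\operatorname{Re}G}$. Thus $|\nabla U|^2-q$ is nonnegative where $U>0$, and nonpositive where $U<0$.

We now take $N=2$. In the upper half plane, set $u_1=\chi U_+$, $u_2=0$, $X=(X^1,X^2)=\nabla(\chi U)$, and $h=\chi_0(|\nabla U|^2-q)$. In the lower half plane, with $\bar x=(x_1,-x_2)$, set
\[
u_1(x)=0,\qquad u_2(x)=u_1(\bar x),\qquad X(x)=(-X^1,X^2)(\bar x),\qquad h(x)=h(\bar x).
\]
The normal component of $X$ is continuous across the axis, so $\dv X$ is bounded, and it vanishes near $0$. Lemma \ref{calib} applies with $X_1=X$, $X_2=-X$, $h_1=h_2=h$, and $W_i=\{u_i>0\}$. The weights $q_1=q_2=\chi_0q+(1-\chi_0)|X|^2$, with $q$ extended evenly, are Lipschitz away from $0$, and have the regularity of $q$ near $0$.

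Near $0$, $\Gamma_1$ is the image of the real axis by $\Phi$. So (a), (b), and (c) follow from \eqref{angle}, and Theorem \ref{sharp} is proved.
\qed

\end{document}
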